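\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\inv}{^{-1}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\setst}[2]{\left\{\,#1\mid#2\,\right\}}
\newcommand{\len}{\mathcal{L}}
\DeclareMathOperator{\pr}{pr}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\theoremstyle{remark}
\newtheorem*{notat}{Notation}
\newtheorem*{rk}{Remark}
\begin{document}

\title[Geodesically automatic groups]{Subgroups and conjugacy in
geodesically automatic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that in a finite-dimensional group with a geodesic automatic
structure, or just a geodesic combing, torsion-free abelian subgroups
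are finitely generated and undistorted, and polycyclic subgroups are
virtually abelian. In particular, such a group contains no lattice in
Nil or Sol. We also solve the conjugacy problem in these groups and
show that centralizers of their elements are finitely generated.
\end{abstract}
\maketitle

\section{Introduction}
Throughout, $G$ is a group with a left-invariant metric $d$ whose balls
are finite, the main example being a word metric. We write
$\abs{g}=d(1,g)$. The \emph{translation number} of $h\in G$ is
$\tau(h)=\lim_{n\to\infty}\abs{h^n}/n$. It is invariant under
conjugation and satisfies $\tau(h^n)=\abs{n}\tau(h)$. For a word
metric, an element of infinite order has translation number zero
exactly when it generates a distorted subgroup, as happens in lattices
in Nil and Sol.

Warshall \cite{W} found dead ends of arbitrarily large depth in such
lattices. He also proved that depth is bounded in any \emph{weakly
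geodesically automatic} group, meaning one with an automatic structure
all of whose words are geodesic. This class contains all shortlex
automatic groups. A bound on depth says nothing about subgroups, since
one may leave a dead end of a subgroup by leaving the subgroup. It is
thus reasonable to ask whether a lattice in Nil or Sol can occur
\emph{inside} a weakly geodesically automatic group.

This belongs to a family of questions as old as automatic groups.
Gersten and Short \cite{GS} showed that a \emph{biautomatic} group has
solvable conjugacy problem, finitely generated centralizers,
undistorted cyclic subgroups and no polycyclic subgroups other than
virtually abelian ones; see also \cite{AB}. Their arguments compare
combing paths with different initial points, over which an automatic
structure gives no control. For automatic groups, the conjugacy problem
and the possibility of a subgroup $BS(1,2)$ are Gersten's problems (H7)
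and (H9) in \cite{BMS}; see \cite{R} for a survey. For combable groups
the conjugacy problem can be unsolvable, by a theorem of Bridson
\cite{Bri}. We answer these questions for geodesic combings of
finite-dimensional groups.

\begin{defin}\label{combing}
A \emph{geodesic combing} of $(G,d)$ is a family of functions
$\kappa_g\colon[0,1]\to G$ with $\kappa_g(0)=1$ and $\kappa_g(1)=g$
such that, for some constant $\mu$,
\[
d(\kappa_g(t),\kappa_g(t'))\le\abs{t-t'}\abs{g}+\mu,\qquad
d(\kappa_g(t),\kappa_{g'}(t))\le\mu\,d(g,g')+\mu
\]
for all $g,g'\in G$ and $t,t'\in[0,1]$.
\end{defin}

A weakly geodesically automatic group has a geodesic combing: choose an
accepted word for $g$ and let $\kappa_g(t)$ be given by its prefix of
length $\lfloor t\abs{g}\rfloor$. In general,
Definition~\ref{combing} implies that $G$ is finitely generated, that
$d$ is quasi-isometric to a word metric and that $G$ is combable in the
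usual sense. Hence $G$ has solvable word problem and is of type
$F_\infty$ (see \cite{A} and \cite{ECHLPT}).

\begin{defin}\label{fd}
We call $G$ \emph{finite-dimensional} if it has finite asymptotic
dimension, or if it acts cellularly, with finite cell stabilizers, on a
contractible CW complex of finite dimension.
\end{defin}

The action need not be cocompact. Every group of finite virtual
cohomological dimension qualifies. So does every combable group which
is linear or, more generally, lies in Kropholler's class
$\mathbf{H}\mathfrak{F}$ (see \cite{KM}).

\begin{prop}\label{subgroups}
Let $G$ be finite-dimensional and have a geodesic combing.
\begin{enumerate}
\item There is $\delta>0$ such that $\tau(h)\ge\delta$ for every
$h\in G$ of infinite order.
\item Every torsion-free abelian subgroup of $G$ is finitely generated
and undistorted.
\item Every virtually polycyclic subgroup of $G$, and every
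torsion-free soluble one, is finitely generated and virtually abelian.
\end{enumerate}
\end{prop}

\begin{cor}\label{nilsol}
A finite-dimensional weakly geodesically automatic group contains no
lattice in Nil or Sol, no copy of $\Q$ and no Baumslag--Solitar group
$BS(k,l)$ with $0<\abs{k}<\abs{l}$.
\end{cor}

\begin{prop}\label{conj}
Let $G$ be finite-dimensional and have a geodesic combing. Then $G$ has
solvable conjugacy problem and finitely many conjugacy classes of
elements of finite order. The centralizer of each element is finitely
generated, and in fact of type $FP_\infty$ over $\Q$.
\end{prop}

Both propositions rest on a description of the sets
\[
M(h,L)=\setst{x\in G}{d(x,hx)\le L}=\setst{x\in G}{\abs{x\inv hx}\le L}.
\]
For $A\subset G$, let $P_s(A)$ be the Rips complex, whose simplices are
the nonempty subsets of $A$ of diameter at most $s$.

\begin{prop}\label{disp}
Let $G$ be finite-dimensional and have a geodesic combing. For every
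$s\ge0$ there is $C=C(s)\ge s$ such that, for all $h\in G$ and all
$L\ge\tau(h)$, the set $M(h,L+C)$ is nonempty and the inclusion
\[
P_s(M(h,L))\longrightarrow P_C(M(h,L+C))
\]
is zero on reduced rational homology. In particular, every $h\in G$ has
a conjugate of length at most $\tau(h)+C(0)$.
\end{prop}

The model for Proposition~\ref{disp} is the work of Croke and Schroeder
\cite{CS} and Ivanov and Kapovitch \cite{IK} on closed manifolds
without conjugate points. There the displacement function has no
critical points besides its minima, because local geodesics in the
universal cover are globally minimizing. That fails even in the
standard Cayley graph of $\Z^2$. We use instead the action of $\Z/p$ on
the space of $h^p$-invariant paths, for a large prime $p$. Applying
Smith theory to a $p$-fold iterate is a familiar device in symplectic
topology; see for example \cite{SZ}. The point here is that we can
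lower the degree of an equivariant cohomology class at a cost in length
proportional to the drop in degree. The drop we need is proportional to
$p$, so the cost per period is bounded.

Our proofs use both hypotheses. We do not settle these questions for
arbitrary automatic groups, nor for groups which merely have a regular
language of geodesics.

\section{Proof of Proposition~\ref{subgroups}}
From now on $G$ is finite-dimensional and has a geodesic combing. In
this section and the next we assume Proposition~\ref{disp}. It is
proved in Section~\ref{main}, along with the following

\begin{lem}\label{cover}
There is a positive integer $k$ with the following property. For every
$s$ there are a number $\rho$ and open sets $U_1,\dots,U_k$ covering
$P_s(G)$ such that each component of each $U_i$ lies in $P_s(B)$ for
some ball $B\subset G$ of radius $\rho$.
\end{lem}

Because of its additive constant, Proposition~\ref{disp} does not
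immediately exclude elements of infinite order with translation number
zero. We exclude them by applying it to many powers at once.

\begin{prop}\label{positive}
If $h\in G$ has infinite order then $\tau(h)>0$.
\end{prop}

\begin{proof}
Suppose $\tau(h)=0$. Take $k$ from Lemma~\ref{cover}, let
$q_1,\dots,q_k$ be distinct primes and let $q$ be their product. For a
$k$-tuple $v$ of nonnegative integers put
\[
h_v=h^{q_1^{v_1}\cdots q_k^{v_k}}.
\]
These elements are distinct and have translation number zero. If every
coordinate of $w-v$ is $0$ or $1$, then $h_w=h_v^j$ with $1\le j\le q$,
so $M(h_v,L)\subset M(h_w,qL)$. Define nondecreasing sequences by
\[
s_0=0,\quad L_0=C(0),\quad s_{i+1}=C(s_i),\quad L_{i+1}=qL_i+C(s_i).
\]
Take $\rho$ and $U_1,\dots,U_k$ from Lemma~\ref{cover} with $s=s_k$.
Let $\nu$ be the number of elements in a ball of radius $L_k+2\rho$,
and fix an integer $n>\nu+2$.

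Divide $I=[0,n]^k$ into unit cubes. For a closed cell $e$ of dimension
$i$, let $h_e=h_v$, where $v$ is the coordinatewise largest vertex of
$e$, and put
\[
A(e)=P_{s_i}(M(h_e,L_i)).
\]
By Proposition~\ref{disp} this is nonempty. If $i>0$, then $A(e')$ lies
in $A'(e)=P_{s_{i-1}}(M(h_e,qL_{i-1}))$ for every proper face $e'$ of
$e$, and the inclusion $A'(e)\to A(e)$ is zero on reduced rational
homology. Set
\[
W=\bigcup_e e\times A(e)\subset I\times P_{s_k}(G),
\]
and let $\pr\colon W\to I$ be the projection. By induction on the
dimension of $e$, we can choose rational cellular chains $z(e)$ in
$e\times A(e)$ such that $z(e)$ is a vertex when $e$ is, and
$\partial z(e)=z(\partial e)$. The same induction gives $\pr_*z(e)=e$,
since $\pr_*z(e)$ is a multiple of $e$ with boundary $\partial e$.

Let $N_i\subset I$ be the union of the two open slabs $t_i<1$ and
$t_i>n-1$. Let $\theta_i\in H^1(W,\pr\inv N_i;\Q)$ be the coboundary of
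the function equal to $0$ over the first slab and $1$ over the second.
Then $\theta_1\cdots\theta_k$ is pulled back from a generator of
$H^k(I,\bigcup N_i;\Q)$, so it is nonzero on the relative cycle $z(I)$.

We now show that this product vanishes. Let $U$ be a component of
$U_i$, and let $x$ be the center of a ball given by Lemma~\ref{cover}.
If $A(e)$ meets $U$ then $\abs{x\inv h_ex}\le L_k+2\rho$, which leaves
at most $\nu$ possibilities for the largest vertex of $e$. So the
values of $t_i$ on $W\cap(I\times U)$ lie in a union of $\nu$ unit
intervals. Since $n-2>\nu$, no path component of
$W_i=W\cap(I\times U_i)$ has points over both slabs. The function
defining $\theta_i$ therefore extends to a function on
$W_i\cup\pr\inv N_i$ which is constant on path components. Hence
$\theta_i$ comes from $H^1(W,W_i\cup\pr\inv N_i;\Q)$. The sets
$W_i\cup\pr\inv N_i$ are open and cover $W$, so
$\theta_1\cdots\theta_k$ comes from $H^k(W,W;\Q)=0$. This is a
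contradiction.
\end{proof}

What remains is an argument with translation numbers of the kind found
in \cite{GS} and \cite{Con}.

\begin{proof}[Proof of Proposition~\ref{subgroups}]
By Proposition~\ref{disp}, every element with $\tau\le1$ is conjugate
into the ball of radius $1+C(0)$. So $\tau$ takes only finitely many
values in $[0,1]$, and (1) follows from Proposition~\ref{positive}.

On a subgroup $\Z^j\le G$ the function $\tau$ is homogeneous and
subadditive, so it extends to a seminorm on $\R^j$. If this were not a
norm, the symmetric convex set where $\tau<\delta$ would have infinite
volume. It would then contain a nonzero lattice point by Minkowski's
theorem, contrary to (1). Thus $\tau$ is a norm, and $\Z^j$ is
undistorted because $\abs{g}\ge\tau(g)$. For some $s$ the inclusion
extends to a simplicial map $\R^j\to P_s(G)$. Pulling back the sets of
Lemma~\ref{cover}, we cover $\R^j$ by $k$ open sets with uniformly
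bounded components. Lebesgue's covering theorem gives $j<k$.

Any torsion-free abelian subgroup $A$ therefore has finite rank, say
$\Z^j\le A\le\Q^j$. By homogeneity, $\tau$ agrees on $A$ with the norm
just constructed. By (1), $A$ is discrete in $\R^j$ and so finitely
generated. This proves (2).

For (3) we use two classical facts (see \cite{S}). A soluble group
whose abelian subgroups are all finitely generated is polycyclic. A
virtually polycyclic group has a torsion-free subgroup $H$ of finite
index whose derived group $H'$ is nilpotent. By (2), it is enough to
show that any such $H\le G$ is virtually abelian.

A nonabelian torsion-free nilpotent group contains elements $x,y$ such
that $z=[x,y]$ is nontrivial and central. Then $z^{n^2}=[x^n,y^n]$, so
$\tau(z)=0$. Hence every torsion-free nilpotent subgroup of $G$ is
abelian, and in particular $H'\cong\Z^j$. Conjugation by $H$ preserves
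the norm $\tau$ on this lattice, so it acts through a finite group. The
centralizer of $H'$ in $H$ thus has finite index. It is nilpotent of
class at most two, hence abelian.
\end{proof}

Corollary~\ref{nilsol} follows. Lattices in Nil and Sol are virtually
polycyclic and not virtually abelian, $\Q$ is not finitely generated,
and the relation $yx^ky\inv=x^l$ forces $\tau(x)=0$ when
$\abs{k}\ne\abs{l}$.

\begin{rk}
Suppose $G$ satisfies the second alternative in Definition~\ref{fd}.
Then it has type $FP_\infty$ and finite rational cohomological
dimension, so its finite subgroups have bounded order by a theorem of
Kropholler \cite{K}. By (2) all its abelian subgroups are then finitely
generated, and (3) holds for all soluble subgroups.
\end{rk}

\section{Proof of Proposition~\ref{conj}}
\begin{proof}
Put $C=C(0)$. An element of finite order has translation number zero,
so it is conjugate into the ball of radius $C$.

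Suppose $h'=x\inv hx$ and let $L=\max(\abs{h},\abs{h'})\ge\tau(h)$.
Both $1$ and $x$ lie in $M(h,L)$. Proposition~\ref{disp}, in degree
zero, gives points $1=x_0,x_1,\dots,x_j=x$ of $M(h,L+C)$ with
$d(x_{i-1},x_i)\le C$. The elements $x_i\inv hx_i$ lead from $h$ to
$h'$ within the ball of radius $L+C$, and each is conjugate to the next
by an element of length at most $C$. After we cut out the stretches
between repetitions, their number is at most the size of this ball. So
$h$ and $h'$ have a conjugator whose word length is bounded by a fixed
exponential function of their word lengths. As the word problem is
solvable, so is the conjugacy problem. (The same deduction is made for
manifolds in \cite{IK}.)

Finally, let $Z(h)$ be the centralizer of $h$. The map
$x\mapsto x\inv hx$ embeds $Z(h)\backslash M(h,j)$ in a ball. Thus
$Z(h)$ acts on each $P_j(M(h,j))$ with finite stabilizers and finitely
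many orbits of simplices. The union of these complexes is the full
simplex on $G$, which is contractible. In this situation Brown's
criterion \cite{Bro} says that $Z(h)$ is of type $FP_\infty$ over $\Q$
provided that the reduced rational homology of each term vanishes in a
later term. This holds by Proposition~\ref{disp}. A group of type
$FP_1$ over $\Q$ is finitely generated.
\end{proof}

\section{Proof of Proposition~\ref{disp}}\label{main}
Give $G\times\Z$ the metric $D((g,i),(g',i'))=d(g,g')+\abs{i-i'}$. Our
first step replaces this group by a space in which paths of nearly
minimal length can be chosen continuously. We give the construction at
the end of the section.

\begin{prop}\label{model}
There are a positive integer $m$ and a number $c\ge1$ with the
following property. For every $h\in G$ there exist a locally finite
simplicial complex $X$ of dimension at most $m$, a simplicial
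automorphism $T$ of $X$ and a surjective function
$\pi\colon X\to G\times\Z$ with $\pi(Tx)=(h,1)\pi(x)$, such that the
following hold for the pseudometric $D(x,y)=D(\pi x,\pi y)$.
\begin{itemize}
\item[(a)] Closed simplices have diameter at most $c$, and bounded sets
lie in finite subcomplexes.
\item[(b)] For every $R$ there is $R'$, independent of $h$, such that
every set of diameter at most $R$ is null-homotopic in a set of
diameter at most $R'$.
\item[(c)] There is a continuous map
$\sigma\colon X\times X\times[0,1]\to X$ with $\sigma(x,y,0)=x$,
$\sigma(x,y,1)=y$, $\sigma(x,x,t)=x$,
$\sigma(Tx,Ty,t)=T\sigma(x,y,t)$ and
\begin{equation}\label{rough}
D(\sigma(x,y,t),\sigma(x,y,t'))\le\abs{t-t'}D(x,y)+c.
\end{equation}
\end{itemize}
\end{prop}

The pseudometric $D$ is $T$-invariant but not continuous. Metric terms
will refer to $D$, and topological terms to the usual topology on $X$.

\begin{lem}\label{ext}
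Suppose $\pi\colon X\to G\times\Z$ is surjective and satisfies
\textup{(b)}. Let $Y$ be a simplicial complex of dimension at most $j$,
and let $\beta\colon Y\to G\times\Z$ be a function taking closed
simplices to sets of diameter at most $R$. Let $f$ be a continuous map
to $X$ from a possibly empty subcomplex of $Y$, with
$D(\pi f,\beta)\le R$. Then $f$ has a continuous extension to $Y$ with
$D(\pi f,\beta)$ bounded in terms of $R$ and $j$, independently of $h$.
\end{lem}

\begin{proof}
Send each remaining vertex $y$ to a point of $\pi\inv(\beta(y))$, and
extend over one skeleton after another using (b).
\end{proof}

In particular, for every $s$ there are a number $R_s$, independent of
$h$, and a continuous map $f_s\colon P_s(G)\to X$ such that
\begin{equation}\label{fs}
D(\pi f_s(\xi),(g,0))\le R_s
\end{equation}
whenever $\xi$ lies in a simplex with vertex $g$.

\begin{proof}[Proof of Lemma~\ref{cover}]
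Take $h=1$ and $k=m+1$. In the barycentric subdivision of $X$, the open
stars of the barycenters of the $(i-1)$-simplices of $X$ are disjoint
and uniformly bounded. Let $U_i$ be the preimage of their union under
$f_s$. These sets cover $P_s(G)$, and \eqref{fs} bounds their
components.
\end{proof}

Most of our work goes into the following version of
Proposition~\ref{disp} for $X$.

\begin{prop}\label{core}
Let $X$ and $T$ be as in Proposition~\ref{model}, and let
$L\ge\tau(h)+1$. Let $F\subset X$ be a finite subcomplex, possibly
empty, on which $D(x,Tx)\le L$. Then there is a nonempty finite
subcomplex $F'\supset F$ on which $D(x,Tx)\le L+(9m+14)c$, such that
$F\to F'$ is zero on reduced rational homology.
\end{prop}

Granting it for the moment, we give the

\begin{proof}[Proof of Proposition~\ref{disp}]
Put $C=s+1+2R_s+(9m+16)c$. Let $A$ be a finite subcomplex of
$P_s(M(h,L))$, and let $F$ be the smallest subcomplex of $X$ containing
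$f_s(A)$. By \eqref{fs} and (a), we have $D(x,Tx)\le L+1+2R_s+2c$ on
$F$. Apply Proposition~\ref{core} with this bound to obtain $F'$.

Sending each vertex $x$ of $F'$ to the $G$-coordinate of $\pi(x)$
defines a simplicial map $\phi\colon F'\to P_C(M(h,L+C))$. In
particular $M(h,L+C)$ is nonempty, as we may take $A$ empty. For
$\xi\in A$, the vertices of the smallest simplices containing $\xi$ and
$\phi f_s(\xi)$ together form a subset of $M(h,L+C)$ of diameter at
most $C$. So the inclusion $A\to P_C(M(h,L+C))$ is linearly homotopic
to $\phi f_s$, which factors through $F\to F'$. Every cycle lies in
some such $A$, and the result follows.
\end{proof}

We now prepare the proof of Proposition~\ref{core}. Fix an odd prime
$p$ and a point $o\in X$. Let $\Omega$ be the space of continuous paths
$\gamma\colon\R\to X$ with $\gamma(t+p)=T^p\gamma(t)$. We give it the
compact-open topology, which is metrizable. The group $\Pi=\Z/p$ acts
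on $\Omega$, its generator $\omega$ acting by
\[
(\omega\gamma)(t)=T\gamma(t-1).
\]

\begin{notat}
Let $S$ be a nonempty finite subset of $\R/p\Z$. Its preimage cuts $\R$
into closed intervals, which we call the \emph{gaps} of $S$ and count
modulo $p$. For $\gamma\in\Omega$, let $\ell_S(\gamma)$ be the sum of
$D(\gamma(t_0),\gamma(t_1))$ over the gaps $[t_0,t_1]$. Put
\[
\len(\gamma)=\sup_S\bigl(\ell_S(\gamma)-c\abs{S}\bigr),\qquad
V(\gamma)=\frac1p\sum_{i=0}^{p-1}D(\gamma(i),T^io).
\]
\end{notat}

The truncated variation $\len$ serves as the length of a path. The
quantity $V$ will confine our constructions to a part of $X$ which does
not depend on $p$. Note that enlarging $S$ cannot decrease $\ell_S$.

\begin{defin}
Let $\lambda\in[0,1]$. The \emph{straightening}
$\gamma_{S,\lambda}\in\Omega$ is defined on each gap $[t_0,t_1]$ of $S$
as follows. Put $t_\lambda=t_0+\lambda(t_1-t_0)$. On $[t_0,t_\lambda]$
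it is the linear reparametrization of
$\sigma(\gamma(t_0),\gamma(t_\lambda),\cdot)$, and on $[t_\lambda,t_1]$
it agrees with $\gamma$. We write $\gamma_S=\gamma_{S,1}$.
\end{defin}

Thus $\gamma_{S,0}=\gamma$, while $\gamma_S$ is determined by $S$ and
the values of $\gamma$ there. The path $\gamma_{S,\lambda}$ depends
continuously on $(\gamma,S,\lambda)$, where finite sets carry the
Hausdorff metric. Indeed, under a limit of sets a gap tends either to a
gap or to a point, and an interval which shrinks to a point causes no
discontinuity because $\sigma(x,x,t)=x$. We also have
$\omega(\gamma_{S,\lambda})=(\omega\gamma)_{S+1,\lambda}$.

\begin{lem}\label{straight}
We have
\[
\len(\gamma_{S,\lambda})\le\len(\gamma)+3c\abs{S}\qquad\text{and}\qquad
\len(\gamma_S)\le\ell_S(\gamma)+c\abs{S}.
\]
If all gaps of $S$ have length at most $q$, then
\[
V(\gamma_{S,\lambda})\le
V(\gamma)+c+\frac{2(q+1)}p\bigl(\len(\gamma)+2c\abs{S}\bigr).
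\]
\end{lem}

\begin{proof}
Let $S'$ consist of $S$ and the points $t_\lambda$, so that
$\abs{S'}\le2\abs{S}$. Given a nonempty finite set $U$, let $U_1$
consist of its points in the open intervals $(t_0,t_\lambda)$, and let
$U_2=U\setminus U_1$. If $j$ points subdivide $[t_0,t_\lambda]$, then
by \eqref{rough} the resulting $j+1$ distances along
$\gamma_{S,\lambda}$ add up to at most
$D(\gamma(t_0),\gamma(t_\lambda))+c(j+1)$. Hence
\begin{align*}
\ell_U(\gamma_{S,\lambda})\le\ell_{U\cup S'}(\gamma_{S,\lambda})
&\le\ell_{U_2\cup S'}(\gamma)+c\abs{U_1}+c\abs{S}\\
&\le\len(\gamma)+c\abs{U}+3c\abs{S}.
\end{align*}
This gives the first inequality. If $\lambda=1$ then $U_2\cup S'=S$,
and the first line gives the second.

For a gap $J=[t_0,t_1]$, let $\delta_J$ be the largest of the finitely
many values of $D(\gamma(t_0),\gamma(t))$ with $t\in J$. Adding to $S$
a maximizing point in each gap shows that
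$\sum_J\delta_J\le\len(\gamma)+2c\abs{S}$. For $t\in J$, inequality
\eqref{rough} gives $D(\gamma(t),\gamma_{S,\lambda}(t))\le2\delta_J+c$.
Each gap contains at most $q+1$ integers, so the last inequality
follows.
\end{proof}

Let $\Sigma_a$ be the unit sphere in $\C^a$, with $\omega$ acting as
multiplication by $e^{2\pi i/p}$. This is a free action on a sphere of
dimension $2a-1$.

\begin{lem}\label{markers}
For each $a\ge1$ there is a continuous map $\zeta\mapsto S_a(\zeta)$
from $\Sigma_a$ to the nonempty finite subsets of $\R/p\Z$ such that
$S_a(\omega\zeta)=S_a(\zeta)+1$, $\abs{S_a(\zeta)}\le3a$ and all gaps
of $S_a(\zeta)$ have length at most $p/a$.
\end{lem}

\begin{proof}
Tuffley \cite[Theorem~4]{T} proved that the space of nonempty subsets
of a circle with at most $2a$ points is homotopy equivalent to
$S^{2a-1}$. It is therefore $(2a-2)$-connected, and we can build an
equivariant map to it from the free $\Pi$-complex $\Sigma_a$, one orbit
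of cells at a time. Now insert into each gap $[t_0,t_1]$ the points
$t_0+jp/a$ which it contains, for $j=1,2,\dots$. This adds at most $a$
points and commutes with rotation. It is continuous in the Hausdorff
metric, since an inserted point can appear or disappear only at $t_1$.
\end{proof}

For a compact metrizable $\Pi$-space $K$, let $H^*_\Pi(K)$ be the
\v{C}ech cohomology of $K\times_\Pi S^\infty$ with coefficients in
$\F_p$. The ring $H^*_\Pi(\mathrm{pt})$ is the tensor product of an
exterior algebra on a class of degree one with the polynomial algebra
$\F_p[u]$, where $u$ is the Euler class of the representation $\C$ and
has degree two. We use two standard facts; see
\cite[Chapter~VII]{Bre} for background.
\begin{itemize}
\item If $j$ exceeds the covering dimension of $K$, then restriction to
the fixed set is an isomorphism $H^j_\Pi(K)\to H^j_\Pi(K^\Pi)$. (The
relative groups are those of the pair $(K/\Pi,K^\Pi)$.) In particular,
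$H^j_\Pi(K)=0$ for such $j$ if there are no fixed points.
\item There is a natural exact Gysin sequence
\[
H^i_\Pi(K)\xrightarrow{u^a}H^{i+2a}_\Pi(K)\to
H^{i+2a}_\Pi(K\times\Sigma_a)\to
H^{i+1}_\Pi(K)\xrightarrow{u^a}H^{i+2a+1}_\Pi(K).
\]
In particular, $u^{a-1}\ne0$ in $H^*_\Pi(\Sigma_a)$.
\end{itemize}

The next lemma lowers degrees by $2a$. By Lemma~\ref{straight}, the
price is an increase of at most $9ca$ in $\len$.

\begin{lem}\label{step}
Let $K\subset\Omega$ be compact and $\Pi$-invariant, let $a\ge1$ and
put
\[
K^+=\setst{\gamma_{S_a(\zeta),\lambda}}{\gamma\in K,\
\zeta\in\Sigma_a,\ \lambda\in[0,1]}.
\]
Then $K^+$ is compact and $\Pi$-invariant and contains $K$. For
$i>3ma$:
\begin{enumerate}
\item every class in $H^{i+2a}_\Pi(K^+)$ restricts on $K$ to a multiple
of $u^a$;
\item every class in $H^i_\Pi(K^+)$ annihilated by $u^a$ restricts on
$K$ to zero.
\end{enumerate}
\end{lem}

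\begin{proof}
The first assertion follows from the continuity and equivariance of
straightening. The maps
$(\gamma,\zeta)\mapsto(\gamma_{S_a(\zeta),\lambda},\zeta)$ form an
equivariant homotopy from the inclusion
$K\times\Sigma_a\to K^+\times\Sigma_a$ to a map with image
\[
K'=\setst{(\gamma_{S_a(\zeta)},\zeta)}{\gamma\in K,\ \zeta\in\Sigma_a}.
\]
Evaluation at the points of $S_a(\zeta)$ embeds the fiber of $K'$ over
$\zeta$ in $X^{3a}$, so the fibers have dimension at most $3ma$. For a
map of compact metric spaces, the dimension of the domain is at most
that of the target plus the largest dimension of a fiber
\cite[Chapter~VI]{HW}. Thus $\dim K'\le3ma+2a-1$. Since $K'$ has no
fixed points, the restriction
\[
H^j_\Pi(K^+\times\Sigma_a)\longrightarrow H^j_\Pi(K\times\Sigma_a)
\]
is zero for $j\ge3ma+2a$.

A class as in (1) therefore has zero image in
$H^{i+2a}_\Pi(K\times\Sigma_a)$, and (1) follows from the Gysin
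sequence of $K$. By the Gysin sequence of $K^+$, a class as in (2) is
the image of an element of $H^{i+2a-1}_\Pi(K^+\times\Sigma_a)$. That
element restricts to zero on $K\times\Sigma_a$, and (2) follows by
naturality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{core}]
By (b), there is a homotopy contracting $F$ to a point $o\in X$. Let
$\widehat F$ be its image. If $F$ is empty, choose any $o$ and let
$\widehat F=\{o\}$. For $x\in X$ define
\[
\gamma^x(i+t)=T^i\sigma(x,Tx,t)\qquad(i\in\Z,\ t\in[0,1]).
\]
For every $p$ this is a fixed point of $\Pi$ in $\Omega$. It is its own
straightening along the integers, so Lemma~\ref{straight} gives
\begin{equation}\label{fixed}
\len(\gamma^x)\le p\,(D(x,Tx)+c).
\end{equation}
Also $V(\gamma^x)=D(x,o)$. Now $\widehat F$ is bounded and
$D(o,T^jo)/j\to\tau(h)+1\le L$. So there is $B\ge0$, independent of
$p$, such that
\begin{equation}\label{slope}
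D(\gamma^x(t),\gamma^x(t'))\le(L+1)\abs{t-t'}+B
\qquad(x\in\widehat F,\ t,t'\in\R).
\end{equation}

Let $\varepsilon=1/(27m(B+c))$, take any prime $p\ge1/\varepsilon$ and
put
\[
a=\lfloor\varepsilon p\rfloor,\qquad b=2ma+1,\qquad
r=\lceil mp/a\rceil,\qquad N=2ma+ra.
\]
Then $a\ge1$, $N>mp$ and
\[
p/a\le2/\varepsilon,\qquad r\le2m/\varepsilon+1,\qquad
ra\le(m+1)p,\qquad 9b(B+c)\le p.
\]
Let $K_0\subset\Omega$ be the compact invariant set consisting of the
paths
\[
(\gamma^x)_{S_b(\zeta),\lambda}\quad(x\in F)\qquad\text{and}\qquad
(\gamma^x)_{S_b(\zeta)}\quad(x\in\widehat F),
\]
where $\zeta\in\Sigma_b$ and $\lambda\in[0,1]$. By
Lemma~\ref{straight} and \eqref{fixed}, paths of the first kind have
$\len\le p(L+c)+9cb$. By Lemma~\ref{straight} and \eqref{slope}, those
of the second kind have $\len\le p(L+1)+3b(B+c)$. Thus
$\len\le p(L+2c)$ on $K_0$.

Define $K_{i+1}=K_i^+$ as in Lemma~\ref{step}, always with the same
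$a$. On $K_r$ we have
\begin{equation}\label{total}
\len\le p(L+2c)+9car\le p\,(L+(9m+11)c).
\end{equation}
Each path in $K_r$ is obtained from some $\gamma^x$ with
$x\in\widehat F$ by $r+1$ straightenings. Each of these uses at most
$p$ points, with gaps of length at most $2/\varepsilon$. By
\eqref{fixed} and \eqref{total}, each is applied to a path for which
$\len/p$ is bounded independently of $p$. As $r$ is also bounded,
Lemma~\ref{straight} gives a number $V_0$, \emph{independent of $p$},
such that $V\le V_0$ on $K_r$.

Let $F'$ be the smallest subcomplex of $X$ containing all points $x$
with
\[
D(x,Tx)\le L+(9m+12)c\qquad\text{and}\qquad D(x,o)\le V_0.
\]
It does not depend on $p$. By (a) it is finite, and
$D(x,Tx)\le L+(9m+14)c$ on it.

Consider the evaluation map
\[
E\colon\Omega\to X^p,\qquad E(\gamma)=(T^{-i}\gamma(i))_{i\in\Z/p}.
\]
It is equivariant when $\Pi$ permutes the factors cyclically. The set
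$Y=E(K_r)$ is compact and has dimension at most $mp$. If $\gamma\in K_r$
and $E(\gamma)=(x,\dots,x)$, then
\[
p\,D(x,Tx)=\ell_{\Z/p}(\gamma)\le\len(\gamma)+cp\qquad\text{and}\qquad
D(x,o)=V(\gamma).
\]
So, identifying $X$ with the diagonal of $X^p$, we get
$Y^\Pi\subset F'$ from \eqref{total}. The map $x\mapsto\gamma^x$ embeds
$F$ in $K_0$, and $E(\gamma^x)=(x,\dots,x)$. Hence
$F\subset Y^\Pi\subset F'$.

Suppose $Y^\Pi$ were empty. Then $u^N$ would vanish on $Y$, and so on
$K_r$. Applying Lemma~\ref{step}(2) $r$ times, always in degrees at
least $4ma$, we would find that $u^{2ma}=u^{b-1}$ vanishes on $K_0$.
This is impossible, since $\zeta\mapsto(\gamma^o)_{S_b(\zeta)}$ is an
equivariant map $\Sigma_b\to K_0$. So $F'$ is nonempty.

Now suppose $F$ is nonempty, and let $\alpha\in H^j(F';\F_p)$. The
class $\alpha u^N\in H^{j+2N}_\Pi(Y^\Pi)$ extends to $Y$, since its
degree exceeds $mp$. Pull an extension back to $K_r$. By $r$
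applications of Lemma~\ref{step}(1), its restriction to $K_0$ equals
$u^{ra}\eta$ for some $\eta\in H^{j+4ma}_\Pi(K_0)$. Multiplication by
$u$ is injective on
$H^*_\Pi(F)=H^*(F;\F_p)\otimes H^*_\Pi(\mathrm{pt})$, so
\[
\eta|_F=\alpha|_F\otimes u^{b-1}.
\]
The map $F\times\Sigma_b\to K_0$ given by $(x,\zeta)\mapsto\gamma^x$ is
equivariantly homotopic to one which factors through $\Sigma_b$: first
straighten along $S_b(\zeta)$, and then move $x$ to $o$ within
$\widehat F$. Pulling $\eta$ back along this map, we see that
\[
\alpha|_F\otimes u^{b-1}\in H^*(F;\F_p)\otimes H^*_\Pi(\Sigma_b)
\]
lies in $1\otimes H^*_\Pi(\Sigma_b)$. Since $u^{b-1}$ is nonzero on
$\Sigma_b$, the class $\alpha|_F$ is a scalar multiple of $1$.

Thus $F\to F'$ is zero on reduced cohomology modulo every sufficiently
large prime. It is a fixed map of finite complexes, so its rank on
reduced cohomology modulo $p$ equals its rank on reduced rational
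homology for all but finitely many $p$. The latter rank is therefore
zero.
\end{proof}

Only the construction of $X$ is left. Choose $n\ge2$ at least as large
as the dimension in Definition~\ref{fd}. Since $G$ is of type
$F_\infty$, it acts freely and cocompactly on an $n$-connected
simplicial complex $Z$ of dimension $n+1$. Choose a representative of
each orbit of open simplices, and let $\pi_0\colon Z\to G$ take the
value $g$ on the $g$-translates of these representatives. We measure
distances in $Z$ by means of $\pi_0$.

Up to translation there are only finitely many subcomplexes of a given
diameter. Hence a bounded subset of the skeleton $Z^{(n)}$ is
null-homotopic in a bounded subset of $Z$, and a sphere of dimension
less than $n$ in $Z^{(n)}$ bounds a disc in $Z^{(n)}$. In both cases
the new diameter is bounded in terms of the old one.

\begin{lem}\label{compress}
There is a piecewise linear map $\psi\colon Z\to Z^{(n)}$ which moves
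points a bounded distance.
\end{lem}

\begin{proof}
We first find a CW complex $Q$ of dimension at most $n$, a continuous
map $f\colon Z\to Q$ and a function $\pi_Q\colon Q\to G$, such that
closed cells have uniformly bounded images under $\pi_Q$ and
$d(\pi_Qf,\pi_0)$ is bounded.

If $G$ has asymptotic dimension at most $n$, then $Z$ has a uniformly
bounded open cover of multiplicity at most $n+1$. Let $Q$ be its nerve
and let $f$ be given by a partition of unity. On each open simplex, let
$\pi_Q$ be the value of $\pi_0$ at some point of the corresponding
intersection.

Otherwise $G$ acts with finite cell stabilizers on a contractible
complex of dimension at most $n$. As the action on $Z$ is free, there
is an equivariant map $f$ from $Z$ to this complex. Its image lies in
an invariant subcomplex $Q$ with finitely many orbits of cells. Choose
representatives of these orbits, write each open cell as the
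$g$-translate of a representative, and let $\pi_Q=g$ on that cell. The
required bounds hold because the stabilizers are finite.

In either case, map each vertex $v$ of $Q$ to a vertex of $Z$ with
$\pi_0$-value $\pi_Q(v)$. Extend over the skeleta of $Q$ using the
discs described above, and compose the resulting map $Q\to Z^{(n)}$
with $f$. Let $\psi$ be a simplicial approximation to the composite on
a subdivision of $Z$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{model}]
In this proof, ``bounded'' means bounded independently of $h$, except
in the phrase ``bounded sets''. We use a mapping telescope, as in
Mather's trick for finitely dominated spaces.

The maps $\psi_i=h^i\psi h^{-i}\colon Z\to Z^{(n)}\subset Z$ move
points a bounded distance, so they are proper. Let $X$ be the union of
the pieces $Z\times[i,i+1]$, $i\in\Z$, where $(z,i+1)$ in the $i$th
piece is identified with $(\psi_i(z),i+1)$ in the next piece. Each
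point has a unique expression $(z,t)$ in the $i$th piece with
$i\le t<i+1$. For this expression put
\[
\pi(z,t)=(\pi_0(z),i),\qquad T(z,t)=(hz,t+1).
\]
Since $h\psi_i=\psi_{i+1}h$, the map $T$ is a homeomorphism. The
function $\pi$ is surjective and $\pi(Tx)=(h,1)\pi(x)$. Bounded sets
are relatively compact, and each point has a neighborhood of bounded
diameter.

The quotient $X/\langle T\rangle$ is the mapping torus of the proper
piecewise linear map $h\inv\psi$. Mapping cylinders of such maps can be
triangulated (see \cite{Coh}), so this is a locally compact polyhedron
of dimension $m=n+2$. Triangulate it so finely that the lifted
simplices have bounded diameter, order its vertices, and lift the
triangulation to $X$. This gives (a).

A set of diameter at most $R$ lies in at most $R+1$ consecutive pieces.
Slide it forward along the telescope to the beginning of the next
piece. It moves a distance bounded in terms of $R$ and arrives in a
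copy of $Z^{(n)}$. It can then be contracted in the corresponding copy
of $Z$, within a set whose diameter is bounded in terms of $R$. This
gives (b), so Lemma~\ref{ext} is available.

For (c), the vertex order determines a $T$-invariant triangulation of
$X\times X$ in which the diagonal is a subcomplex. On the diagonal put
$\sigma(x,x,t)=x$. We extend $\sigma$ by induction on dimension,
treating one simplex in each $T$-orbit and defining it on the others by
equivariance. At each stage \eqref{rough} will hold with a bounded
constant. There are at most $2m+1$ stages.

Let $\Delta$ be a simplex not contained in the diagonal, suppose
$\sigma$ is defined on $\partial\Delta\times[0,1]$, and fix
$(x,y)\in\Delta$. The two coordinates of any point of $\Delta$ are a
bounded distance from $x$ and $y$ respectively. The combing of $G$ and
the linear combing of $\Z$ give a geodesic combing of $G\times\Z$.
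Translate it to start at $\pi x$, and call the resulting paths
$\kappa_v$, for $v\in G\times\Z$.

Regard $\Delta$ as the cone on $\partial\Delta$, with coordinates
$(\xi,\lambda)$, where $\xi\in\partial\Delta$ and $\lambda$ runs from
$0$ on the boundary to $1$ at the cone point. (If $\Delta$ is a vertex
there is only the cone point.) Define
$\beta\colon\Delta\times[0,1]\to G\times\Z$ to be $\kappa_{\pi y}(t)$
over the cone point, and for $\lambda<1$ by
\[
\beta(\xi,\lambda,t)=
\begin{cases}
\kappa_{\pi\sigma(\xi,\lambda)}(t/\lambda)&\text{if }t<\lambda,\\
\pi\sigma(\xi,t)&\text{if }t\ge\lambda.
\end{cases}
\]
Write $O(1)$ for a quantity bounded independently of $h$ and $\Delta$.
By the inductive hypothesis,
$D(x,\sigma(\xi,\lambda))\le\lambda D(x,y)+O(1)$. Using the first
inequality of Definition~\ref{combing} on $[0,\lambda]$ and the
inductive hypothesis on $[\lambda,1]$, we obtain
\begin{equation}\label{beta}
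D(\beta(\xi,\lambda,t),\beta(\xi,\lambda,t'))\le\abs{t-t'}D(x,y)+O(1).
\end{equation}

Every point of $\Delta\times[0,1]$ has a neighborhood whose image under
$\beta$ has diameter $O(1)$. Where $t\ne\lambda$ and $\lambda<1$, this
follows from the continuity of $\sigma$ and the two inequalities of
Definition~\ref{combing}. Near a point with $0<t=\lambda<1$, both
formulas give values within $O(1)$ of $\pi\sigma(\xi,\lambda)$. Near
$t=\lambda=0$, both give values within $O(1)$ of $\pi x$. Finally, for
$\lambda$ close to $1$, the point $\sigma(\xi,\lambda)$ is within
$O(1)$ of $y$ for all $\xi$, so $\beta(\xi,\lambda,t)$ is within $O(1)$
of $\kappa_{\pi y}(t)$.

We may therefore triangulate $\Delta\times[0,1]$ so finely that $\beta$
takes simplices to sets of diameter $O(1)$. On the boundary of
$\Delta\times[0,1]$ the map $\sigma$ is prescribed, by induction on
$\partial\Delta\times[0,1]$ and by the two projections on
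$\Delta\times\{0,1\}$. There $\pi\sigma$ is within $O(1)$ of $\beta$.
Lemma~\ref{ext} extends $\sigma$ over $\Delta\times[0,1]$ with
$\pi\sigma$ still within $O(1)$ of $\beta$. By \eqref{beta}, inequality
\eqref{rough} holds on $\Delta$ with a bounded constant. This completes
the induction, and we take $c\ge1$ to exceed the constants obtained for
(a) and (c).
\end{proof}

\end{document}
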